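# The gentle Grothendieck–Teichmüller group is not the absolute Galois group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\widehat{GT}_0$ be the gentle (or coarse) profinite Grothendieck–Teichmüller group, defined by the hexagon relations. We determine its image at every finite level: the only constraint is one equation in a Schur cover. We deduce that the hexagons do not imply the pentagon. In fact $\widehat{GT}$, and hence the absolute Galois group $G_{\mathbb Q}$, has infinite index in $\widehat{GT}_0$. The main tool is a Gaschütz lemma for profinite groups of punctured spheres. We also construct fake GT-shadows and prove the conjecture of Bortnovskyi, Dolgushev, Holikov and Pashkovskyi that all dihedral GT-shadows are arithmetical.

## 1. Introduction

### 1.1. Definitions

In the braid group $B_3$ put
$$x=\sigma_1^2,\quad y=\sigma_2^2,\quad z=(xy)^{-1},\quad a=\sigma_1\sigma_2\sigma_1,\quad b=\sigma_1\sigma_2,\quad c=a^2=b^3.$$
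Then $B_3=\langle a,b\mid a^2=b^3\rangle$ and $a=b\sigma_1$. Conjugation by $a$ exchanges $\sigma_1$ and $\sigma_2$. The pure braid group is $P_3=F_2\times\langle c\rangle$, where $F_2=\langle x,y\rangle$. Homomorphisms of profinite groups are always continuous, and generation is topological.

The group $\widehat{GT}_0$ of Harbater and Schneps [HS] is called $\widehat{GT}_{gen}$ in [DG, BDHP]. It consists of the pairs $(m,f)\in\widehat{\mathbb Z}\times[\widehat F_2,\widehat F_2]$ that satisfy the hexagons
$$\sigma_1^\lambda f^{-1}\sigma_2^\lambda f=f^{-1}\sigma_1\sigma_2x^{-m}c^m,\qquad f^{-1}\sigma_2^\lambda f\sigma_1^\lambda=\sigma_2\sigma_1y^{-m}c^mf,\tag{H}$$
where $\lambda=2m+1$, and for which $x\mapsto x^\lambda$, $y\mapsto f^{-1}y^\lambda f$ is an automorphism of $\widehat F_2$. Such a pair acts on $\widehat B_3$ by an automorphism $T=T_{m,f}$ with
$$T(\sigma_1)=\sigma_1^\lambda,\quad T(\sigma_2)=f^{-1}\sigma_2^\lambda f,\quad T(a)=f^{-1}a^\lambda,\quad T(c)=c^\lambda$$
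(see [DG, §2]).

Drinfeld's group $\widehat{GT}$ [Dr] is the closed subgroup cut out by the pentagon in $\widehat B_4$:
$$f(x_{23},x_{34})\,f(x_{12}x_{13},x_{24}x_{34})\,f(x_{12},x_{23})=f(x_{12},x_{23}x_{24})\,f(x_{13}x_{23},x_{34}).\tag{P}$$
Here $x_{i,i+1}=\sigma_i^2$ and $x_{i,i+2}=\sigma_{i+1}\sigma_i^2\sigma_{i+1}^{-1}$. By work of Belyi, Drinfeld and Ihara [Ih2],
$$G_{\mathbb Q}\subseteq\widehat{GT}\subseteq\widehat{GT}_0.$$

A *level* is a finite index normal subgroup $N$ of $B_3$ contained in $P_3$. Let $n(N)$ be the least common multiple of the orders of $x,y,c$ modulo $N$.

A *GT-shadow* with target $N$ is a pair $(m\bmod n(N),\ f\bmod N)$, with $f\in[F_2,F_2]$ and $2m+1$ prime to $n(N)$, which satisfies (H) modulo $N$ and defines a surjection $B_3\to B_3/N$ [DG]. It is *genuine* if it comes from $\widehat{GT}_0$, and *fake* otherwise. It is *arithmetical* if it comes from $G_{\mathbb Q}$.

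### 1.2. Previous results

Guillot [Gu] and Dolgushev–Guynee [DG] express $\widehat{GT}_0$ as an inverse limit of computable finite groups. These descriptions bound its finite images from above. The criterion for genuineness in [DG] requires lifting a shadow to every deeper level. Lochak and Schneps [LS1] found necessary conditions coming from torsion elements.

Lower bounds have come from Galois theory. Bortnovskyi, Dolgushev, Holikov and Pashkovskyi [BDHP] proved that the shadows attached to dihedral 2-groups are arithmetical, and conjectured the same for all dihedral groups. They knew no fake shadow. They also knew no proof without Galois theory that $\lambda:\widehat{GT}_0\to\widehat{\mathbb Z}^\times$ is onto.

For graded Lie algebras, the pentagon has long been known to impose new conditions (see [Ih1]). The Lie algebra with the pentagon is now described by the recent proof of the Deligne–Drinfeld conjecture (see [Wi]). These results do not produce profinite solutions of (H). To our knowledge, no element of $\widehat{GT}_0$ was known to lie outside $G_{\mathbb Q}$.

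### 1.3. New results

**Theorem A.** *The group $\widehat{GT}$ has infinite index in $\widehat{GT}_0$. There is even an element $(0,f)\in\widehat{GT}_0$ that violates the pentagon although $f$ is trivial in every finite solvable quotient of $F_2$. The Ihara embedding $G_{\mathbb Q}\to\widehat{GT}_0$ is not surjective, and these two profinite groups are not isomorphic.*

This follows from an exact description of $\widehat{GT}_0$ at every finite level.

For a finite group $G$, let $G^*\to G$ be a Schur cover. It is a finite central extension, and every complex projective representation of $G$ lifts to a linear representation of $G^*$. Every homomorphism $\rho:B_3\to G$ has a lift $\rho^*:B_3\to G^*$. Indeed, if lifts of $\rho(a),\rho(b)$ satisfy $\tilde a^2=\epsilon\tilde b^3$ with $\epsilon$ central, replace them by $\epsilon\tilde a,\epsilon\tilde b$. We often denote a braid and its images in $G$ and $G^*$ by the same letter.

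Call a level $N$ *saturated* if $N\subseteq P_3^{\,n(N)}[P_3,P_3]$. For any level $N$ and any multiple $n$ of $n(N)$, the level $N'=N\cap P_3^{\,n}[P_3,P_3]$ is saturated, and $n(N')=n$.

**Theorem B.** *Let $\rho:B_3\to G$ be an epimorphism onto a finite group. Fix a lift $\rho^*$ and $\lambda\in\widehat{\mathbb Z}^\times$.*

*(a) Let $\rho':B_3\to G$ be another epimorphism. There is $(m,f)\in\widehat{GT}_0$ with $2m+1=\lambda$ and $\rho\circ T_{m,f}$ conjugate to $\rho'$ if and only if $\rho'$ has a lift $\rho'^*$ such that*
$$\rho'^*(g)\text{ is conjugate in }G^*\text{ to }\rho^*(g)^\lambda\quad\text{for each }g\in\{a,b,\sigma_1\}.$$

*(b) Suppose $\ker\rho$ is a saturated level, and let $\bar f\in\rho([F_2,F_2])$. There is $(m,f)\in\widehat{GT}_0$ with $2m+1=\lambda$ and $\rho(f)=\bar f$ if and only if $\bar f^{-1}a$ and $\sigma_1$ generate $G$, and there are $u,v\in G^*$ such that $uau^{-1}=\bar f^{-1}a$ in $G$ and*
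$$ua^\lambda u^{-1}=vb^\lambda v^{-1}\sigma_1^\lambda\quad\text{in }G^*.\tag{1}$$

By (b), a finite computation decides whether any given shadow is genuine. The case $G=1$ of (a) proves that $\lambda$ is onto without using the Ihara embedding.

A *trivalent dessin* is a finite transitive set for $B_3/\langle c\rangle=PSL_2(\mathbb Z)$. Its *passport* lists the cycle types of $a,b,\sigma_1$. For a passport $\Pi$ of degree $d\ge8$, let $\Omega_\Pi$ be the set of isomorphism classes of such dessins with passport $\Pi$ and monodromy group $A_d$.

**Theorem C.** *The homomorphism*
$$\widehat{GT}_0\longrightarrow\widehat{\mathbb Z}^\times\times\prod_\Pi\operatorname{Sym}(\Omega_\Pi)$$
*is onto, and the numbers $|\Omega_\Pi|$ are unbounded. Consequently even the closed normal subgroup generated by $G_{\mathbb Q}$ has infinite index in $\widehat{GT}_0$.*

Section 6 gives fake shadows that satisfy the Lochak–Schneps conditions. Our last theorem is independent of the others and gives quotients that $G_{\mathbb Q}$ does reach.

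**Theorem D.** *(a) Every GT-shadow whose target lies in the dihedral poset of [BDHP] is arithmetical.*

*(b) Let $G$ be a finite group with trivial centre and a rigid triple of rational conjugacy classes. There is a homomorphism $\widehat{GT}_0\to G$ that is surjective on $G_{\mathbb Q}$. In particular, all symmetric groups and the Monster are quotients of $\widehat{GT}$.*

Part (a) is Conjecture 5.1 of [BDHP]. Part (b) addresses Question 1.6 of [LS2], on non-abelian finite quotients of $\widehat{GT}$.

We do not decide Ihara's question of whether $G_{\mathbb Q}=\widehat{GT}$. Theorem A shows that a positive answer must use the pentagon.

## 2. A Gaschütz lemma for punctured spheres

Let $\mathcal F$ be the profinite group $\langle t_1,\dots,t_r\mid t_1\cdots t_r=1\rangle$.

**Theorem 2.1.** *Let $\rho:\mathcal F\to G$ be an epimorphism onto a finite group. Put $g_i=\rho(t_i)$, and choose lifts $\tilde g_i\in G^*$ with product $1$. Let $\lambda\in\widehat{\mathbb Z}^\times$, and let $u_1,\dots,u_r\in G$ have lifts $\tilde u_i\in G^*$. The following are equivalent.*

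*(i) There are $\hat u_i\in\rho^{-1}(u_i)$ such that $t_i\mapsto\hat u_it_i^\lambda\hat u_i^{-1}$ defines an automorphism of $\mathcal F$.*

*(ii) The elements $u_ig_i^\lambda u_i^{-1}$ generate $G$, and the elements $\tilde h_i=\tilde u_i\tilde g_i^\lambda\tilde u_i^{-1}$ satisfy $\tilde h_1\cdots\tilde h_r=1$.*

The product condition is a form of the lifting invariant of Fried and Serre; see [Se1], and [El] for its use with dessins. The Conway–Parker theorem [FV] shows that this invariant controls braid orbits when there are many branch points. Theorem 2.1 needs no such assumption. Its proof combines Gaschütz's counting argument [Ga] with a relative Frobenius formula. Formulas of this kind for surface groups are due to Turaev [Tu].

To see that (i) implies (ii), apply the homomorphism $\mathcal F\to G^*$, $t_i\mapsto\tilde g_i$. For the rest of this section assume (ii).

Let $\pi:H\to G$ be an epimorphism of finite groups with kernel $K$. For $\mathbf w\in H^r$ put
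$$\nu(\mathbf w)=\#\{(k_1,\dots,k_r)\in K^r:\ k_1w_1k_1^{-1}\cdots k_rw_rk_r^{-1}=1\}.$$

**Lemma 2.2.** *If $\pi(w_i)=g_i$, $\pi(v_i)=u_i$ and $w_i'=v_iw_i^\lambda v_i^{-1}$, then $\nu(\mathbf w')=\nu(\mathbf w)$.*

*Proof.* Put $S(w)=\sum_{k\in K}kwk^{-1}\in\mathbb C[H]$. The number $\nu(\mathbf w)$ is the coefficient of $1$ in $S(w_1)\cdots S(w_r)$. Hence
$$\nu(\mathbf w)=\frac1{|H|}\sum_V\dim V\cdot\operatorname{tr}\big(S(w_1)\cdots S(w_r)\mid V\big),$$
where $V$ runs over the irreducible representations of $H$.

Let $U$ be a $K$-isotypic component of $V$. The operator $S(w)$ commutes with $K$, so it preserves $U$. It also maps $U$ into $wU$. It therefore vanishes on $U$ if $wU\ne U$.

By Clifford's theorem, $G$ permutes the isotypic components transitively. The $g_i$ generate $G$. So if there are several components, each is moved by some $w_i$, and $V$ contributes zero. The same holds for $\mathbf w'$, whose image also generates $G$.

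Each remaining $V$ has the form $W_V\otimes M$, where $K$ acts irreducibly on $W_V$ and trivially on $M$. The group $G$ acts by conjugation on $\operatorname{End}_K(V)=\operatorname{End}(M)$. This gives a projective representation of $G$ on $M$. Lift it to $Q:G^*\to GL(M)$.

Let $H^*=H\times_GG^*$. For $(h,\tilde g)\in H^*$, the operator $h\circ(1\otimes Q(\tilde g))^{-1}$ commutes with $\operatorname{End}(M)$. So $h$ acts on $V$ as
$$R(h,\tilde g)\otimes Q(\tilde g)$$
for a unique $R(h,\tilde g)\in GL(W_V)$. By uniqueness, $R$ is a representation of the finite group $H^*$ that extends the action of $K$. Let $\psi_V$ be its character. By Schur's lemma, for $(w,\tilde g)\in H^*$ the element $S(w)$ acts as
$$\frac{|K|}{\dim W_V}\,\psi_V(w,\tilde g)\cdot\big(1\otimes Q(\tilde g)\big).$$
Since $\tilde g_1\cdots\tilde g_r=1$, we get
$$\nu(\mathbf w)=\sum_V\frac{(\dim V)^2}{|H|}\left(\frac{|K|}{\dim W_V}\right)^{r}\ \prod_{i=1}^r\psi_V(w_i,\tilde g_i),\tag{2}$$
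where the sum is over the $K$-isotypic $V$. Since $\tilde h_1\cdots\tilde h_r=1$, the same formula with the arguments $(w_i',\tilde h_i)$ gives $\nu(\mathbf w')$.

The element $(w_i',\tilde h_i)$ is conjugate in $H^*$ to $(w_i,\tilde g_i)^\lambda$, by $(v_i,\tilde u_i)$. Let $\gamma$ be the automorphism of the maximal cyclotomic field that raises roots of unity to the power $\lambda$. Then $\psi_V(w_i',\tilde h_i)=\gamma(\psi_V(w_i,\tilde g_i))$. The coefficients in (2) are rational, so
$$\nu(\mathbf w')=\gamma(\nu(\mathbf w))=\nu(\mathbf w).\qquad\square$$

*Proof that (ii) implies (i).* Let $H$ be a finite quotient of $\mathcal F$ through which $\rho$ factors, with $\pi$ and $K$ as above. Let $C_i$ be the $K$-conjugacy class of the image of $t_i$. Put
$$D_i=\{v_iw^\lambda v_i^{-1}:w\in C_i\}.$$
This set does not depend on the lift $v_i\in H$ of $u_i$.

Let $L\le H$ satisfy $\pi(L)=G$. Let $n_C(L)$ be the number of tuples in $\prod_i(C_i\cap L)$ with product $1$, and let $e_C(L)$ be the number of those that generate $L$. Define $n_D(L)$ and $e_D(L)$ likewise.

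Choose the $v_i$ inside $L$. Then $w\mapsto v_iw^\lambda v_i^{-1}$ is a bijection $C_i\cap L\to D_i\cap L$. It carries each $(K\cap L)$-conjugacy class onto a class of the same size.

The number of tuples with product $1$ in a product $E_1\times\dots\times E_r$ of such classes is
$$\nu(\mathbf w)\prod_i\frac{|E_i|}{|K\cap L|},$$
where $w_i\in E_i$ and $\nu$ is computed for $L\to G$. Lemma 2.2, applied to $L\to G$, therefore gives $n_C(L)=n_D(L)$.

Every tuple counted generates a subgroup that maps onto $G$. Thus
$$n_C(L)=\sum_{L'\le L,\ \pi(L')=G}e_C(L'),$$
and likewise for $D$. Induction on $|L|$ gives $e_C(L)=e_D(L)$. The images of the $t_i$ show that $e_C(H)>0$. Hence $e_D(H)>0$.

Let $X_H\subseteq\prod_i\rho^{-1}(u_i)$ be the set of tuples $(\hat u_i)$ for which the images of the $\hat u_it_i^\lambda\hat u_i^{-1}$ generate $H$ and have product $1$. We have shown that this closed set is nonempty. It shrinks as $H$ grows, so by compactness some tuple lies in every $X_H$. That tuple defines a surjective endomorphism of $\mathcal F$. A surjective endomorphism of a finitely generated profinite group is an automorphism. $\square$

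## 3. Proof of Theorem B

**Lemma 3.1.** *In the setting of Theorem B, suppose $u,v\in G^*$ satisfy (1), and $uau^{-1}$ and $\sigma_1$ generate $G$. Then $\widehat B_3$ has an automorphism $\phi$ with*
$$\phi(\sigma_1)=\sigma_1^\lambda,\qquad\phi(c)=c^\lambda,\qquad\rho(\phi(a))=ua^\lambda u^{-1}\ \text{ in }G.$$

*Proof.* Take $r=3$ and map $\mathcal F$ onto $\widehat B_3$ by $(t_1,t_2,t_3)\mapsto(a^{-1},b,\sigma_1)$. Apply Theorem 2.1 with conjugators $(u,v,1)$. We obtain generators
$$A=\hat ua^\lambda\hat u^{-1},\qquad B=\hat vb^\lambda\hat v^{-1}$$
of $\widehat B_3$ with $B^{-1}A=\hat w\sigma_1^\lambda\hat w^{-1}$. Here $\hat u,\hat v,\hat w$ have the same images in $G$ as $u,v,1$. After conjugating by $\hat w^{-1}$ we may assume $\hat w=1$.

Since $A^2=c^\lambda=B^3$, the assignment $a\mapsto A$, $b\mapsto B$ defines an endomorphism $\phi$. It is surjective, hence an automorphism. $\square$

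Write $\operatorname{Inn}(g)$ for $h\mapsto ghg^{-1}$.

**Lemma 3.2.** *Let $\phi$ be an automorphism of $\widehat B_3$ with $\phi(\sigma_1)=\sigma_1^\lambda$ and $\phi(c)=c^\lambda$, where $\lambda=2m+1$.*

*(i) One of $\phi$ and $\operatorname{Inn}(\sigma_1)\circ\phi$ induces the identity on the quotient $S_3$.*

*(ii) Suppose $\phi$ does, and put $f_0=a^\lambda\phi(a)^{-1}$. Then $f_0\in x^ky^{-k}[\widehat F_2,\widehat F_2]$ for some $k\in\widehat{\mathbb Z}$. For $f=y^kf_0x^{-k}$ we have $(m,f)\in\widehat{GT}_0$ and $T_{m,f}=\operatorname{Inn}(x^k)\circ\phi$.*

*Proof.* (i) In $S_3$, the element $\phi(\sigma_1)$ maps to $(12)$, and $\phi(\sigma_2)$ maps to a different transposition. Conjugation by $(12)$ exchanges the two possibilities.

(ii) We have $f_0\in\widehat P_3$. The equation $\phi(a)^2=c^\lambda$ gives $af_0a^{-1}=f_0^{-1}$. Write $f_0\equiv x^ky^lc^j$ in the abelianization $\widehat{\mathbb Z}^3$ of $\widehat P_3$. The last equation forces $l=-k$ and $j=0$. Thus $f\in[\widehat F_2,\widehat F_2]$.

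Put $T=\operatorname{Inn}(x^k)\circ\phi$. Then $T(\sigma_1)=\sigma_1^\lambda$ and
$$T(a)=f^{-1}ac^m=ac^mf.$$
Applying $T$ to $\sigma_2=a\sigma_1a^{-1}$ gives $T(\sigma_2)=f^{-1}\sigma_2^\lambda f$. Applying it to $\sigma_1\sigma_2=a\sigma_1^{-1}$ and to $\sigma_2\sigma_1=\sigma_1^{-1}a$ gives the two relations (H). Finally, $T$ is an automorphism of $\widehat P_3=\widehat F_2\times\overline{\langle c\rangle}$ that maps each factor into itself. So it is bijective on $\widehat F_2$. $\square$

The next lemma is the theorem of Lochak and Schneps [LS1] in the form we need.

**Lemma 3.3.** *For $(m,f)\in\widehat{GT}_0$, the elements $T(a)$ and $T(b)$ are conjugate in $\widehat B_3$ to $a^\lambda$ and $b^\lambda$ respectively.*

*Proof.* The quotient $\widehat B_3/\overline{\langle c\rangle}$ is the free profinite product of groups of orders 2 and 3. Every element of finite order in it is conjugate into a factor [HR]. So $T(a)$ is conjugate to $a^j$ for some $j\in\widehat{\mathbb Z}$. The map $T$ acts by $\lambda$ on $\widehat B_3^{ab}=\widehat{\mathbb Z}$, so $3j=3\lambda$ and $j=\lambda$. The argument for $b$ is the same. $\square$

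*Proof of Theorem B(a).* For necessity, take a suitable conjugate of $\rho^*\circ T$ and use Lemma 3.3.

For sufficiency, conjugate $\rho'^*$ so that $\rho'^*(\sigma_1)=\rho^*(\sigma_1)^\lambda$. Applying $\rho'^*$ to $a=b\sigma_1$ then gives a solution of (1). Lemma 3.1 produces $\phi$ with $\rho\circ\phi=\rho'$. By Lemma 3.2, $\phi$ differs from some $T_{m,f}$ by an inner automorphism. $\square$

*Proof of Theorem B(b).* For necessity, use Lemma 3.3 to write $T(a)=\hat ua^\lambda\hat u^{-1}$ and $T(b)=\hat vb^\lambda\hat v^{-1}$. The images of $\hat u,\hat v$ in $G^*$ satisfy (1). Since $T(a)=f^{-1}a^\lambda$ and $a^\lambda=ac^m$, we have $\hat ua\hat u^{-1}=f^{-1}a$. This element and $\sigma_1$ generate $\widehat B_3$ because $T$ is onto.

For sufficiency, take $\phi$ from Lemma 3.1. Then $\rho(\phi(a))=\bar f^{-1}a^\lambda$. So $\phi$ induces the identity on $S_3$, and the element $f_0$ of Lemma 3.2 maps to $\bar f$.

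Put $n=n(\ker\rho)$. Since $\ker\rho$ is saturated and $\bar f\in\rho([F_2,F_2])$, the element $f_0$ is trivial in $P_3/P_3^{\,n}[P_3,P_3]$. Thus $n$ divides $k$. So $\rho(x^k)=\rho(y^k)=1$, and $\rho(f)=\bar f$. $\square$

## 4. Proof of Theorem A

Fix a prime $p\ge5$, and consider the epimorphism
$$\mu:B_3\to SL_2(\mathbb F_p),\qquad\sigma_1\mapsto\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad\sigma_2\mapsto\begin{pmatrix}1&0\\-1&1\end{pmatrix}.$$
We show that the hexagons allow $\mu(f)$ to vary while the metabelian image of $f$ stays trivial, in a way that the pentagon forbids. The choice of $\mu$ was suggested by the formulas for the Galois action on $SL_2$ in [NS], which we do not use.

**Proposition 4.1.** *Let $N$ be a level such that $PSL_2(\mathbb F_p)$ is not a composition factor of $B_3/N$. There is $(0,f)\in\widehat{GT}_0$ with $f\equiv1\bmod N$ and $\mu(f)=\mu(yx^{-1})$.*

*Proof.* Replace $N$ by $N\cap P_3^{\,n}[P_3,P_3]$, where $n=2p\cdot n(N)$. This adds only abelian composition factors. Put $G_1=B_3/N$ and $S=SL_2(\mathbb F_p)$.

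These groups have no common nontrivial quotient, so $\rho:B_3\to G=G_1\times S$ is onto. Its kernel is a saturated level, because $\mu(x),\mu(y),\mu(c)$ have orders $p,p,2$. The group $S$ is perfect and has trivial Schur multiplier. So we may take $G^*=G_1^*\times S$.

Take $\lambda=1$ and $u=v=(1,\mu(x))$. The element $u$ commutes with $\sigma_1$ in $G^*$. Conjugating $a=b\sigma_1$ by $u$ therefore gives (1). For the same reason, $uau^{-1}$ and $\sigma_1$ generate $G$. We have $uau^{-1}=\bar f^{-1}a$ with
$$\bar f=aua^{-1}u^{-1}=(1,\mu(yx^{-1})).$$
Finally, $\rho([F_2,F_2])$ is the commutator subgroup of $\rho(P_3)=(P_3/N)\times S$, so it contains $\bar f$. Apply Theorem B(b). $\square$

Let $M_p=F_2''F_2^{2p^2}$, where $F_2''$ is the second derived subgroup. It is characteristic of finite index in $F_2$. Hence $N_p=M_p\times\langle c\rangle$ is a level, and $B_3/N_p$ is solvable.

**Proposition 4.2.** *If $f\in\widehat F_2$ satisfies (P) and is trivial modulo $M_p$, then $\mu(f)$ fixes the vector $e=(0,1)^{\mathsf T}$.*

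*Proof.* Let $B_4$ act on the affine plane $\mathbb F_p^2$ by
$$\sigma_1(\xi,\eta)=(\xi+\eta,\eta),\quad\sigma_2(\xi,\eta)=(\xi,\eta-\xi),\quad\sigma_3(\xi,\eta)=(\xi+\eta-1,\eta).$$
The first two maps are $\mu(\sigma_1)$ and $\mu(\sigma_2)$, and the first and third commute. Conjugation by the translation by $e$ fixes the second map and sends the first to the third. So the braid relations hold.

The linear part of this action is the composite of $\mu$ with the homomorphism $B_4\to B_3$ that fixes $\sigma_1,\sigma_2$ and sends $\sigma_3$ to $\sigma_1$. That homomorphism sends $x_{13}$ to $x^{-1}y^{-1}c$ and $x_{24}$ to $y^{-1}x^{-1}c$. Thus it sends
$$\begin{aligned}(x_{12}x_{13},\,x_{24}x_{34})&\mapsto(y^{-1}c,\ y^{-1}c),\\(x_{12},\,x_{23}x_{24})&\mapsto(x,\ x^{-1}c),\\(x_{13}x_{23},\,x_{34})&\mapsto(x^{-1}c,\ x).\end{aligned}$$

For each of these three pairs, the linear parts generate an abelian group of exponent dividing $2p$. The two affine maps therefore generate a metabelian group of exponent dividing $2p^2$. So $f$ evaluates to the identity on all three pairs.

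The pentagon now says that $f(x_{23},x_{34})f(x_{12},x_{23})$ acts trivially. The first factor fixes the point $e$, because $\sigma_2$ and $\sigma_3$ do. The second factor acts as $\mu(f)$. Hence $\mu(f)e=e$. $\square$

*Proof of Theorem A.* We have
$$\mu(yx^{-1})e=(-2,5)^{\mathsf T}\ne e.$$
So whenever $N\subseteq N_p$, the element given by Proposition 4.1 violates the pentagon.

Suppose the closed subgroup $\widehat{GT}$ had finite index. It would then be open. So for some level $N_0$ it would contain every $(0,f)\in\widehat{GT}_0$ with $f\equiv1\bmod N_0$. Taking $p>|B_3/N_0|$ and $N=N_0\cap N_p$ gives a contradiction.

Next take $p=5$, and let $N$ run over all levels with $B_3/N$ solvable. By compactness, one element of $\widehat{GT}_0$ satisfies Proposition 4.1 for all of them. Its $f$ is trivial in every finite solvable quotient of $F_2$, and it violates the pentagon.

An isomorphism $\widehat{GT}_0\cong G_{\mathbb Q}$ would give a proper closed subgroup of $G_{\mathbb Q}$ isomorphic to $G_{\mathbb Q}$. This subgroup would lie in $G_k$ for some number field $k\ne\mathbb Q$. Neukirch's theorem [NSW, (12.1.9)] says that if $G_k$ has a closed subgroup isomorphic to $G_{\mathbb Q_\ell}$, then $k$ has a place above $\ell$ of local degree one. This would hold for every prime $\ell$.

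By Chebotarev's theorem, every element of $G_{\mathbb Q}$ would then fix an embedding $k\to\overline{\mathbb Q}$. But a transitive permutation group on a finite set with at least two points has an element without fixed points. This is a contradiction. $\square$

The proof gives an explicit genuine shadow that is not arithmetical. Its target is $N_5\cap\ker\mu$, and it has $m=0$, $f\equiv1\bmod N_5$ and $\mu(f)=\mu(yx^{-1})$.

## 5. Proof of Theorem C

A dessin in $\Omega_\Pi$ is an epimorphism $B_3\to A_d$ up to conjugation by $S_d$. Such an epimorphism kills $c$, and sends $a$ and $b$ to elements of orders 2 and 3. The group $\widehat{GT}_0$ acts by $\rho\mapsto\rho\circ T^{-1}$. It preserves passports by Lemma 3.3.

For $d\ge8$, the Schur cover of $A_d$ is the double cover $2.A_d$. We use two facts.

1. *Elements of order 2 or 3 with the same cycle type are conjugate in $A_d$.* Each such element commutes with an odd permutation.

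2. *The two lifts of an involution are conjugate in $2.A_d$.* Write the involution as $(12)(34)w$, where $w$ is even and fixes $1,2,3,4$. A lift of $(13)(24)$ anticommutes with the lifts of $(12)(34)$ and commutes with those of $w$.

By compactness, it suffices to prove surjectivity for finitely many passports. Let $\rho_j:B_3\to A_{d_j}$ represent all their dessins, once each. Fix $\lambda$ and a permutation $\pi$ of the indices that preserves passports. Choose a conjugate $\rho_j'$ of $\rho_{\pi(j)}$ under $S_{d_j}$ with $\rho_j'(\sigma_1)=\rho_j(\sigma_1)^\lambda$.

Since $\operatorname{Aut}(A_d)=S_d$, distinct dessins have distinct kernels. So both $\rho=(\rho_j)$ and $\rho'=(\rho_j')$ map onto $G=\prod_jA_{d_j}$. The Schur cover of $G$ is $\prod_j2.A_{d_j}$.

We check the condition of Theorem B(a) in each factor. By fact 1, $\rho_j'(b)$ has a lift $\tilde b$ conjugate to $\rho_j^*(b)^\lambda$. Put $\tilde a=\tilde b\,\rho_j^*(\sigma_1)^\lambda$. This is a lift of $\rho_j'(a)$. By facts 1 and 2, it is conjugate to $\rho_j^*(a)^\lambda$. Since $\rho_j^*(c)$ is central,
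$$\tilde a^2=\rho_j^*(c)^\lambda=\tilde b^3.$$
So $a\mapsto\tilde a$, $b\mapsto\tilde b$ is the required lift of $\rho'_j$. This proves surjectivity.

The group $A_d$ has $d^{d/2+o(d)}$ involutions and $d^{2d/3+o(d)}$ elements of order 3. Liebeck and Shalev [LiS] proved that a random pair of such elements generates $A_d$ with probability tending to 1. Hence there are $d^{d/6+o(d)}$ trivalent dessins of degree $d$ with monodromy $A_d$. There are only $e^{O(\sqrt d)}$ passports, so the $|\Omega_\Pi|$ are unbounded.

Taking signs gives an epimorphism $\widehat{GT}_0\to\widehat{\mathbb Z}^\times\times\{\pm1\}^{\mathbb N}$. By the Kronecker–Weber theorem, the image of $G_{\mathbb Q}$ projects isomorphically onto the first factor. This image is therefore a closed normal subgroup of infinite index. $\square$

## 6. Fake shadows satisfying the Lochak–Schneps conditions

Let $\theta$ and $\tau$ be the automorphisms of $F_2=P_3/\langle c\rangle$ induced by conjugation by $a$ and $b$. Thus $\theta$ exchanges $x$ and $y$, and $\tau$ sends $x\mapsto y\mapsto z\mapsto x$. Modulo $c$ we have $z=byb^{-1}$ and $T(b)=f^{-1}bx^{-m}$. So every $(m,f)\in\widehat{GT}_0$ satisfies
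$$T(z)=w^{-1}z^\lambda w,\qquad w=\tau(f)\,y^mf.\tag{3}$$

For $m=0$, the hexagons modulo $N$ read
$$f\theta(f)\equiv1,\qquad\tau^2(f)\tau(f)f\equiv1.$$
When $3\mid n(N)$, the Lochak–Schneps conditions ask for $g,h\in F_2$ with $f\equiv\theta(g)^{-1}g\equiv\tau(h)^{-1}h$. See [BDHP, §§1.4 and 2].

Fix a prime $p\ge7$, and let $\gamma_j$ be the lower central series of $F_2$. For $j\le5$, the $j$-th lower central quotient of $F_2/F_2^p$ is the degree $j$ part $L_j$ of the free Lie algebra over $\mathbb F_p$ on $X,Y$. Put $Z=-X-Y$ and
$$\psi=(\operatorname{ad}_X^2+\operatorname{ad}_Y^2-2\operatorname{ad}_Z^2)[X,Y]\in L_4.$$
Choose $f\in\gamma_4$ with class $\psi$, and let $N=(F_2^p\gamma_5\cap F_2^3\gamma_2)\times\langle c\rangle$. Then $n(N)=3p$.

**Proposition 6.1.** *The pair $(0,f)$ is a fake GT-shadow with target $N$, and it satisfies the Lochak–Schneps conditions.*

*Proof.* Since $L_4\cong\operatorname{Sym}^2(L_1)\otimes L_2$, we have
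$$\psi\ne0,\qquad\theta\psi=-\psi,\qquad(1+\tau+\tau^2)\psi=0.$$
So the hexagons hold modulo $N$. Surjectivity holds because $f$ is central in $P_3/N$. For the Lochak–Schneps conditions, take $g,h\in\gamma_4$ with classes $\psi/2$ and $(2\psi+\tau\psi)/3$.

Suppose the shadow comes from an element of $\widehat{GT}_0$, whose $m$ is then divisible by $p$. Evaluate $T(x)T(y)T(z)=1$ in $F_2/F_2^p\gamma_6$, using (3). This gives
$$[Y,\psi]+[Z,\psi+\tau\psi]=0\quad\text{in }L_5.$$
The bracket $L_1\otimes L_4\to L_5$ is a surjection between spaces of dimension 6, so it is injective. Since $Y,Z$ form a basis of $L_1$, we get $\psi=0$. This is a contradiction. $\square$

## 7. Proof of Theorem D

### 7.1. Dihedral shadows

Let $D_n=\langle r,s\mid r^n,s^2,(rs)^2\rangle$, and define $\delta_n:F_2\to D_n$ by $x\mapsto r$, $y\mapsto rs$. The dihedral poset consists of levels $K^{(n)}$, and it suffices to treat even $n\ge4$ [BDHP, §3].

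We use the following description from [BDHP, §4.1]. The shadows with target $K^{(n)}$ form a group. This group embeds in $\mathbb Z/(n/2)\rtimes(\mathbb Z/2n)^\times$ by
$$(m,f)\mapsto(k,2m+1),\qquad\text{where }\delta_n(f)=r^{2k}.$$
The kernel of its projection to $(\mathbb Z/2n)^\times$ is generated by $(2,1)$.

The cyclotomic character is onto, so it suffices to reach this kernel. Let $g\in G_{\mathbb Q^{ab}}$, with image $(0,f_g)$. There is $k\in\widehat{\mathbb Z}$ with $\delta_n(f_g)=r^{2k}$ for all $n$. Then $g$ acts on $D_n$ by $r\mapsto r$, $rs\mapsto r^{1-4k}s$. This action is trivial exactly when $n\mid4k$.

We compute the action a second way. In Ihara's construction [Ih2], $\widehat F_2$ is the Galois group of the maximal extension of $\overline{\mathbb Q}(t)$ unramified outside $0,1,\infty$, taken inside the Puiseux series in $t$. The element $g$ acts on the coefficients of these series, and on $\widehat F_2$ by conjugation.

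The kernel of $\delta_n$ is normally generated by $x^n,y^2,z^2$. It therefore corresponds to the field $\overline{\mathbb Q}(w)$ with
$$t=\frac{4w^n}{(1+w^n)^2},\qquad w\in4^{-1/n}t^{1/n}\big(1+t\,\mathbb Q[[t]]\big).$$
Define $\kappa\in\widehat{\mathbb Z}$ by $g(2^{1/n})=\zeta_n^\kappa2^{1/n}$ for all $n$. Then $g(w)=\zeta_n^{-2\kappa}w$. So $g$ commutes with the deck transformation $w\mapsto\zeta_nw$, and it commutes with $w\mapsto1/w$ exactly when $n\mid4\kappa$.

Comparing the two computations for all $n$ gives $k\widehat{\mathbb Z}=\kappa\widehat{\mathbb Z}$.

For $d\ge3$ the real field $\mathbb Q(2^{1/d})$ is not normal. So $2^{1/d}\in\mathbb Q^{ab}$ exactly when $d\le2$. Hence the homomorphism $\kappa$ maps $G_{\mathbb Q^{ab}}$ onto $2\widehat{\mathbb Z}$. Choose $g$ with $\kappa=2$. Then $k\widehat{\mathbb Z}=2\widehat{\mathbb Z}$, and the shadow of $g$ generates the kernel. $\square$

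### 7.2. Rigid groups

We use an elementary case of Belyi cuspidalization; compare [Ts]. For rigidity, and for the rigid rational triples in $S_d$ and in the Monster, see [Se2, Chapter 7].

Let $X=\mathbb P^1_{\mathbb Q}\setminus\{0,1,\infty\}$ and
$$E=\widehat F_2\rtimes\widehat{GT}_0\ \supseteq\ \widehat F_2\rtimes G_{\mathbb Q}=\pi_1(X).$$
By the definition and (3), each element of $E$ sends $x,y,z$ to $\widehat F_2$-conjugates of their $\lambda$-th powers.

The rigid triple defines a geometrically connected $G$-cover of $X$ over $\mathbb Q$. By Hilbert's irreducibility theorem, it has a specialization with group $G$ at some rational number $q=k/(k+l)\in(0,\tfrac12)$, where $k,l$ are positive integers. Put
$$\beta(w)=\frac{w^k(1-w)^l}{q^k(1-q)^l},\qquad U=\beta^{-1}(X).$$
Let $W=\pi_1(U_{\overline{\mathbb Q}})\subseteq\widehat F_2$ be the open subgroup defined by the étale cover $\beta$.

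The dessin of $\beta$ is the tree with two black vertices, of degrees $k\ne l$, joined through one white vertex of degree 2. It is the only dessin with its ramification indices, and it has no nontrivial automorphism. Thus $E$ preserves the $\widehat F_2$-conjugacy class of $W$, and $W$ is its own normalizer in $\widehat F_2$. The normalizer $E_W$ of $W$ in $E$ is therefore an extension of $\widehat{GT}_0$ by $W$. It contains $\pi_1(U)$.

The group $E_W$ permutes the cusps of $U$, preserving their images under $\beta$ and their ramification indices. So it fixes the cusps $0,1,\infty,q$. It sends an inertia generator at each of them to a $W$-conjugate of its $\lambda$-th power.

The *open inclusion* $U\subseteq X$ and the $G$-cover give an epimorphism $\varphi:W\to G$. It kills inertia at all cusps other than $0,1,\infty$. For $h\in E_W$, so does $\varphi\circ\operatorname{Inn}(h)$. By rationality, the two maps have the same local classes at $0,1,\infty$. By rigidity and the triviality of the centre,
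$$\varphi\circ\operatorname{Inn}(h)=\operatorname{Inn}(\tilde\varphi(h))\circ\varphi$$
for a unique $\tilde\varphi(h)\in G$. This defines a continuous homomorphism $\tilde\varphi:E_W\to G$ extending $\varphi$. By uniqueness, its restriction to $\pi_1(U)$ is the monodromy of the $G$-cover over $\mathbb Q$.

Let $I\subseteq W$ be an inertia group at $q$, and let $D$ be its normalizer in $E_W$. Since the cusp $q$ is fixed, $D$ maps onto $\widehat{GT}_0$. Cuspidal inertia groups are self-normalizing in $W$, so $D/I\cong\widehat{GT}_0$.

Since $\tilde\varphi(I)=1$, we obtain a homomorphism $\widehat{GT}_0\to G$. The group $D\cap\pi_1(U)$ is a decomposition group at $q$. So the restriction of this homomorphism to $G_{\mathbb Q}$ is the specialization at $q$, which is onto. $\square$
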